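\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Opers and algebraic $(A,B,A)$-branes}
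\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every complex simple group, we show that the opers on a compact Riemann surface meet each algebraic isotropic subvariety of the character variety in a discrete set. In particular, the opers whose monodromy extends over a given $3$-manifold are discrete. For the branes fixed by an orientation reversing involution, the intersection points persist as the complex structure varies, which gives a simultaneous uniformization theorem for opers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Opers were defined by Beilinson and Drinfeld \cite{BD} in the course of quantizing the Hitchin system, where they parametrize the possible eigenvalues of the Hamiltonians. For the group $PSL(2,\C)$ they are the classical complex projective structures, and through them one obtains both the uniformization of Riemann surfaces and the deformation theory of Kleinian groups.

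Let $G$ be a complex simple group of adjoint type, and $X$ a complex structure on a closed oriented surface $\Sigma$ whose components have genus at least $2$. The $G$-opers on $X$ are flat connections forming an affine space $\Op(X)$, modelled on the base of the Hitchin fibration. Their monodromies form a transcendental complex Lagrangian submanifold of the character variety. In the language of Kapustin and Witten \cite{KW}, this is an $(A,B,A)$-brane.

Topology provides other $(A,B,A)$-branes, which are algebraic. Baraglia and Schaposnik \cite{BS} showed that the representations fixed by an anti-holomorphic involution $f$ form such a brane $\CL_f$, and related it to the representations of a $3$-manifold bounded by $\Sigma$. The intersection of $\Op(X)$ with a second brane is expected to be the spectrum of a quantum integrable system \cite{NW,NRS,GW}, and the first question about it is whether it is discrete. The two branes have complementary dimensions, but this does not rule out components of positive dimension.

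The answer has been known for particular branes. In rank one, Faltings \cite{Fa} treated real monodromy, and Dumas \cite{Du} proved discreteness for the representations which extend over a $3$-manifold, deducing that skinning maps are finite-to-one. Baba \cite{Ba} treated pairs of projective structures with the same monodromy, and showed that such pairs can be continued as the two complex structures vary. In higher rank, the case of an oper and an anti-oper on the same curve is the subject of conjectures in \cite{EFK,GW}, and Dimakis and Wentworth \cite{DW} recently proved that $SL(n,\C)$-opers meet the real locus transversally. We answer the question of discreteness for all algebraic branes and all $G$:

\vspace{0.1in}
\noindent{\bf Theorem \ref{thm:main}.} Let $\CL$ be an algebraic set of representations which is invariant under conjugation and isotropic for the Goldman form. Then the opers on $X$ with monodromy in $\CL$ form a closed discrete subset of $\Op(X)$.
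\vspace{0.1in}

To our knowledge this is new even for $PSL(2,\C)$. The idea is to use the two sides of an $(A,B,A)$-brane against each other. For example, the brane $\CL_f$ of \cite{BS} is complex as a set of flat connections, and yet it lies over a real subspace of the Hitchin base. Since the same base parametrizes opers holomorphically, there should be no room for a complex curve in the intersection. For a general brane we replace the real subspace by the vanishing of a real symplectic form.

After fixing notation in Section \ref{sec:branes}, we construct in Section \ref{sec:prim} a primitive $\eta$ of this real form which has logarithmic growth. In Section \ref{sec:action} we show that on $\Op(X)$ it is the differential of a function which grows much faster. On an algebraic brane $\eta$ is closed, and in Section \ref{sec:disc} we obtain from these facts a proper pluriharmonic function on the intersection. The theorem then follows from the minimum principle.

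In Section \ref{sec:top} we turn to involutions and $3$-manifolds, and extend the discreteness theorem of Dumas to all ranks:

\vspace{0.1in}
\noindent{\bf Theorem \ref{thm:3man}.} If $M$ is a compact oriented $3$-manifold with oriented boundary $\Sigma$, the opers on $X$ whose flat connection extends over $M$ form a closed discrete set. The same holds for the opers whose monodromy is fixed by an orientation reversing diffeomorphism of $\Sigma$.
\vspace{0.1in}

Finally, in Section \ref{sec:vary} we let $X$ move in the Teichm\"uller space $\CT$ of $\Sigma$.

\vspace{0.1in}
\noindent{\bf Theorem \ref{thm:cover}.} Let $f$ be an orientation reversing involution of $\Sigma$, and $\CZ_f$ the space of marked opers whose monodromy is fixed by $f$. Then $\CZ_f\to\CT$ is locally a finite branched covering, and every real analytic path in $\CT$ lifts from any initial point. In particular, each connected component of $\CZ_f$ maps onto $\CT$.
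\vspace{0.1in}

When $f$ exchanges two copies of a surface, this is an analogue for every $G$ of the simultaneous uniformization theorem of Bers, and of the result of \cite{Ba} for opposite orientations. We make no claim that the intersections are transverse, or that every brane contains an oper.

The proof in \cite{Du} also opposes isotropy to complex analyticity, by means of $\R$-trees and measured foliations, which we do not use. Several of our tools come from elsewhere. The description of the Goldman form by the bar complex is that of Weinstein \cite{We}. The form $\nu$ below is the Wess--Zumino--Witten action in Iwasawa coordinates (see \cite{Ga}), and $\kappa$ is the symplectic form of the Heisenberg double \cite{AM}. The primitive $\eta$ plays the role of the volume form of \cite{CCGLS}, and our action function is a relative of the renormalized volume \cite{KS}.

\section{Representations and $(A,B,A)$-branes}\label{sec:branes}

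Throughout the paper $\Sigma$ may be disconnected, each component has genus at least $2$ and carries a base point, and complex structures are compatible with the orientation. The letters $c$ and $C$ denote positive constants which may change from line to line.

Let $(e_-,2H,e_1)$ be a principal $\mathfrak{sl}_2$-triple in the Lie algebra $\fg$ of $G$, and $\fg_m$ the eigenspace of $\ad H$ with eigenvalue $m\in\mathbb{Z}$. Thus $e_-\in\fg_{-1}$ and $e_1\in\fg_1$. Fix a hermitian form on $\fg$ for which the $\fg_m$ are orthogonal, and an orthonormal basis. The adjoint representation makes $G$ a closed subgroup of $S=SL(n,\C)$, where $n=\dim\fg$.

\subsection{The symplectic form}

For smooth maps $g,h$ from a manifold to $S$, we write
\[
\chi(g)=\tfrac13\tr (g^{-1}dg)^3,\qquad (g|h)=\tr(g^{-1}dg\wedge dh\,h^{-1}).
\]
Expanding $(gh)^{-1}d(gh)$ gives the Polyakov--Wiegmann identities
\begin{equation}\label{eq:pw}
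\chi(gh)=\chi(g)+\chi(h)-d(g|h),\qquad (g|h)+(gh|l)=(h|l)+(g|hl).
\end{equation}

Let $\CR$ be the product, over the components $\Sigma_i$, of the affine varieties $\Hom(\pi_1(\Sigma_i),G)$. Each factor carries its own conjugation action. A choice of generators embeds $\CR$ in a power of $S$. By a form on $\CR$ we mean the restriction of a smooth form on this power, and identities between such forms are understood after pullback by any smooth map with image in $\CR$. We put $\ell(g)=1+\log\|g\|$ for the operator norm, and let $\ell(\rho)$ be the maximum of $\ell(\rho(\gamma))$ over the generators. For each fixed group element $\gamma$ one has $\ell(\rho(\gamma))\le C\ell(\rho)$.

In the universal cover of each component choose a lift $z_0$ of the base point, and a fundamental polygon with smooth sides and vertices in the orbit of $z_0$. Let $D$ be the union of these polygons. Then
\[
\partial D=\sum_j(\sigma_j-\gamma_j\sigma_j),
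\]
where the side $\sigma_j$ runs from $\delta_j^-z_0$ to $\delta_j^+z_0$. The fundamental class is represented in the bar complex by the cycle
\[
\mathbf{c}=\sum_j\big([\gamma_j|\delta_j^-]-[\gamma_j|\delta_j^+]\big).
\]
Indeed, in homogeneous notation the cone on $\partial D$ is $\sum_j (1,\delta_j^-,\delta_j^+)-(1,\gamma_j\delta_j^-,\gamma_j\delta_j^+)$, and modulo the group action this differs from $\mathbf{c}$ by the boundary of $\sum_j(1,\gamma_j,\gamma_j\delta_j^-,\gamma_j\delta_j^+)$.

A form $\alpha$ on $S\times S$ gives a form $\langle\alpha,\mathbf{c}\rangle$ on $\CR$, on replacing each $[\gamma|\delta]$ by $\alpha(\rho(\gamma),\rho(\delta))$. On tangent cocycles $u,v$, the form
\[
\Omega=\big\langle(\,\cdot\,|\,\cdot\,),\mathbf{c}\big\rangle
\]
is $u\cup v-v\cup u$ evaluated on $[\Sigma]$ by means of the Killing form. Hence, up to a constant factor, it is the form of Goldman \cite{Go}.

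\begin{defn}
An \emph{algebraic brane} is a Zariski closed, conjugation invariant subset $\CL\subset\CR$ on whose smooth locus $\Omega$ vanishes.
\end{defn}

We do not require $\CL$ to have maximal dimension. A point of $\CR$ is \emph{simple} if on each component it is irreducible with trivial centralizer. The conjugacy classes of simple points form a smooth symplectic variety $\CM$. Any isotropic algebraic subvariety of $\CM$ gives an algebraic brane, namely the closure of its preimage.

\subsection{The brane of opers}\label{sec:opers}

Let $K$ be the canonical bundle of $X$. The hyperbolic metric gives the Lie algebra bundle $E=\bigoplus_m\fg_m\otimes K^m$ an $SU(n)$-structure, with a connection $\nabla^0$ which preserves the grading. Extend $e_1$ to a basis $e_1,\dots,e_r$ of its centralizer with $e_i\in\fg_{d_i-1}$, where $d_i\ge2$. Every oper on $X$ is isomorphic to exactly one of the flat connections
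\[
\nabla_q=\nabla^0+\ad\Big(e_-+\psi e_1+\sum_i q_ie_i\Big),\qquad q=(q_i)\in\bigoplus_iH^0(X,K^{d_i})
\]
(see \cite{BD,DFK}). Here $\psi$ is a fixed multiple of the metric, so that $\psi e_1$ is an $E$-valued form of type $(0,1)$, while $e_-$ and $q_ie_i$ have type $(1,0)$. We identify $\Op(X)$ with this vector space. The monodromy of an oper is simple \cite[Section 3.1]{BD}.

An $SU(n)$-bundle on a surface is trivial. We choose a smooth $SU(n)$-frame of $E$ which at each base point is the identification with $\fg$ given by a unit cotangent vector. For $t>0$, let $t^H$ act on $\fg_m\otimes K^m$ by $t^m$. In our frame $\nabla^0=d+A^0$ and $t^{-H}\nabla_q\,t^H=d+A_{q,t}$, where
\begin{equation}\label{eq:A}
A_{q,t}=A^0+\Theta,\qquad \Theta=\ad\Big(te_-+t^{-1}\psi e_1+\sum_it^{1-d_i}q_ie_i\Big).
\end{equation}

Any flat connection $d+A$ with $A$ traceless determines a map $g$ from the universal covers to $S$, and a monodromy $\rho$, by
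\begin{equation}\label{eq:dev}
g^{-1}dg=A,\qquad g(z_0)=1,\qquad g(\gamma z)=\rho(\gamma)g(z).
\end{equation}
The monodromy $\rho_{q,t}$ of $A_{q,t}$ lies in $\CR$. The map $q\mapsto\rho_q:=\rho_{q,1}$ is holomorphic, and $\rho_{q,t}=t^{-H}\rho_q\,t^H$.

To measure the size of an oper, choose hermitian norms on the spaces $H^0(X,K^{d_i})$, put $N=\prod d_i$, and define the smooth proper function
\[
t(q)=\Big(1+\sum_i\|q_i\|^{2N/d_i}\Big)^{1/2N}.
\]

\section{A primitive of the real symplectic form}\label{sec:prim}

In this section we shall construct a primitive of $\im\Omega$ and bound its integrals. Let $U=SU(n)$, let $T\subset U$ be the diagonal torus, and let $P\subset S$ be the group of upper triangular matrices with positive diagonal. We write $g=pk$, with $p\in P$ and $k\in U$, for the Iwasawa decomposition. The symmetric space $Y=S/U$ has base point $o$ and is identified with $P$. For $y=p\cdot o$ we set
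\[
u_i(y)=\log p_{ii},\qquad \zeta_i(y)=p_{i,i+1}/p_{ii}.
\]

\subsection{Forms on the group}

Define a real $2$-form on $S$ by $\nu(g)=\im(p|k)$. Let $\CN$ be the cone of nilpotent matrices, and measure distances to it in the Hilbert--Schmidt norm.

\begin{lem}\label{lem:nu}
We have $d\nu=-\im\chi$. Moreover $\nu(g)=Q(k\,g^{-1}dg\,k^{-1})$, where $Q$ is a real quadratic expression with constant coefficients which, for a traceless matrix $B$ and a complex coordinate $z=x_1+ix_2$, satisfies
\[
Q(B\,dz)\ \ge\ \dist(B,\CN)^2\,dx_1\wedge dx_2 .
\]
\end{lem}

\begin{proof}
The form $\chi(p)$ vanishes because $p$ is triangular, and $\chi(k)$ is real. Thus the first claim follows from \eqref{eq:pw}.

Write $\Xi=k\,g^{-1}dg\,k^{-1}=p^{-1}dp+dk\,k^{-1}$ as the sum $\Xi_-+\Xi_0+\Xi_+$ of its lower, diagonal and upper parts. Then
\[
p^{-1}dp=\Xi_++\Xi_-^*+\re\Xi_0,\qquad dk\,k^{-1}=\Xi_--\Xi_-^*+i\im\Xi_0,
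\]
and so $\nu=Q(\Xi)$ with
\[
Q(\Xi)=\im\tr\big((\Xi_++\Xi_-^*)\wedge\Xi_-\big)+\tr(\re\Xi_0\wedge\im\Xi_0).
\]
In particular $Q(B\,dz)=(2|B_-|^2+|B_0|^2)\,dx_1\wedge dx_2$. The coefficient is at least $|B-B_+|^2$, and $B_+\in\CN$.
\end{proof}

On $S\times S$ consider the form
\[
\kappa(g,h)=\nu(g)+\nu(h)-\nu(gh)+\im(g|h).
\]
By \eqref{eq:pw} and Lemma \ref{lem:nu} it is closed, and it satisfies
\begin{equation}\label{eq:cocycle}
\kappa(g,h)+\kappa(gh,l)=\kappa(h,l)+\kappa(g,hl).
\end{equation}
Let $w_i\in U$ act by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ on the coordinates $i,i+1$ and trivially on the others. Let
\[
\beta_i=\log(1+|\zeta_i|^2)\,d\arg\zeta_i .
\]
This is a smooth $1$-form on $Y$, since $|\zeta|^2d\arg\zeta=\im(\bar\zeta\,d\zeta)$.

\begin{lem}\label{lem:kappa}
The form $\kappa$ is pulled back from $U\times Y$ by the map $(pk,h)\mapsto(k,h\cdot o)$, and vanishes on $U\times\{o\}$. Moreover:
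\begin{enumerate}
\item $\kappa(ab,y)=\kappa(a,by)+\kappa(b,y)$ if $a,b$ both take values in $U$, or are both constant;
\item $\kappa(\tau,y)=-2\,d\big(\sum_iu_i(y)\,d\vartheta_i\big)$ for $\tau=\mathrm{diag}(e^{i\vartheta_1},\dots,e^{i\vartheta_n})\in T$;
\item $\kappa(w_i,y)=-d\beta_i$, and $\beta_i$ is bounded in the invariant metric of $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p,p'$ take values in $P$, and $k,k'$ in $U$. The form $\nu$ vanishes on $P$ and on $U$, and $(p|p')$ and $(k|k')$ are real. Hence $\kappa(p,p')=\kappa(k,k')=\kappa(p,k)=0$. Applying \eqref{eq:cocycle} to $(p,p',k')$ and to $(p,k,k')$ gives $\kappa(p,h)=\kappa(g,k)=0$ for all $g,h$. Applying it again gives $\kappa(pg,h)=\kappa(g,h)=\kappa(g,hk)$. This proves the first assertion.

In both cases of (1) we have $\kappa(a,b)=0$, so (1) follows from \eqref{eq:cocycle}. The Iwasawa decomposition of $\tau p$ is $(\tau p\tau^{-1})\tau$, so that
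\[
\kappa(\tau,p)=\im(\tau|p)-\im(\tau p\tau^{-1}|\tau)=\sum_i(d\vartheta_i\wedge du_i-du_i\wedge d\vartheta_i),
\]
which is (2). Part (3) is a calculation in rank one, given in Appendix \ref{app}.
\end{proof}

\subsection{Growth of the primitive}

By a \emph{semialgebraic family of paths} we mean a semialgebraic map defined on $\Lambda\times[0,1]$, for a real semialgebraic set $\Lambda$, which is continuous in the second variable. Each path in such a family is rectifiable.

\begin{prop}\label{prop:lambda}
There is a smooth $1$-form $\lambda$ on $S\times S$ with $d\lambda=\kappa$ and the following properties.
\begin{enumerate}
\item There is a constant $C$ such that, for all $g\in S$ and all smooth paths $h:[0,1]\to S$,
\[
\Big|\int\lambda(g,h)\Big|\le C\Big(\ell(h(0))+\int_0^1\|h^{-1}\dot h\|\,ds\Big).
\]
\item For each semialgebraic family of paths in $S\times S$ there is a constant $C$ such that every path $(g,h)$ of the family satisfies
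\[
\Big|\int\lambda(g,h)\Big|\le C\max_s\ell(h(s)).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal I$ be the homotopy operator of the geodesic contraction of $Y$ to $o$. It acts on forms on the product of any manifold with $Y$, and commutes with pullback in the first factor. Since $\kappa$ vanishes on $U\times\{o\}$, the form $\lambda=\mathcal I\kappa$ is a primitive of $\kappa$ on $U\times Y$. We pull it back to $S\times S$.

Every element of $U$ is a product, in a fixed pattern, of elements of the subgroups $SU(2)$ acting on consecutive coordinates. Using Euler angles in each of them, we find constants $b_1,\dots,b_m\in U$ such that
\[
\varpi:T^{m+1}\to U,\qquad (\tau_0,\dots,\tau_m)\mapsto\tau_0b_1\tau_1\cdots b_m\tau_m
\]
is surjective. By the Bruhat decomposition each $b_j$ is a product of matrices $w_i$ and of elements $a$ of $P$ or $T$, and for such a constant $a$ we have $\kappa(a,y)=0$. Thus Lemma \ref{lem:kappa} gives $\varpi^*\kappa=d\lambda'$ on $T^{m+1}\times Y$, where $\lambda'$ is a finite sum of terms of the two kinds
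\begin{equation}\label{eq:terms}
-2u_i(ky)\,d\vartheta,\qquad -\beta_i(aky).
\end{equation}
Here $k\in U$ is a final segment of the word defining $\varpi$, the function $e^{i\vartheta}$ is an entry of some $\tau_j$, and $a\in S$ is constant. These terms vanish on $T^{m+1}\times\{o\}$. Therefore
\begin{equation}\label{eq:homotopy}
\varpi^*\lambda=\mathcal I\,d\lambda'=\lambda'-d(\mathcal I\lambda').
\end{equation}

When the $\tau_j$ are held fixed, the terms of the first kind vanish. Those of the second kind are uniformly bounded, because $ak$ is an isometry of $Y$. The function $\mathcal I\lambda'$ is the integral of $\lambda'$ along the geodesic from $o$ to $y$, and so
\begin{equation}\label{eq:ends}
|\mathcal I\lambda'|\le C\dist(o,y)\le C\ell(h)\qquad\text{for }y=h\cdot o.
\end{equation}
For (1), choose a point of $T^{m+1}$ over the unitary part of $g$ and integrate \eqref{eq:homotopy}, noting that the length of the path $h\cdot o$ is at most $C\int\|h^{-1}\dot h\|\,ds$.

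For (2), lift the unitary part of $g$ by a semialgebraic section of $\varpi$, which need not be continuous. The Iwasawa decomposition is semialgebraic. Hence so are the functions $e^{i\vartheta}$ and $\zeta=\zeta_i(aky)$ of \eqref{eq:terms}, as functions on $\Lambda\times[0,1]$. By cell decomposition \cite[Chapters 3 and 7]{vdD}, for each path we can divide $[0,1]$ into points and open intervals, in number bounded over the family, so that on each interval:
\begin{itemize}
\item the lifted path is $C^1$;
\item each $\zeta$ vanishes either identically or nowhere;
\item the real and imaginary parts of each $e^{i\vartheta}$, and of each $\zeta/|\zeta|$ that is defined, are monotone.
\end{itemize}
On such an interval $\int|d\vartheta|$ and $\int|d\arg\zeta|$ are at most $4$, while the coefficients $u_i(ky)$ and $\log(1+|\zeta|^2)$ are bounded by $C\ell(h)$. So the integral of $\lambda'$ is at most $C\max\ell(h)$ in absolute value. By \eqref{eq:homotopy} and \eqref{eq:ends} the same holds for $\lambda$, and we sum over the intervals.
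\end{proof}

\begin{defn}
We denote by $\eta$ the real $1$-form $\langle\lambda,\mathbf{c}\rangle$ on $\CR$.
\end{defn}

Since $\mathbf{c}$ is a cycle, the terms involving $\nu$ cancel in $d\eta=\langle\kappa,\mathbf{c}\rangle$. Together with Proposition \ref{prop:lambda}, this gives the following:

\begin{cor}\label{cor:eta}
We have $d\eta=\im\Omega$. For each semialgebraic family of paths $\rho(s)$ in $\CR$ there is a constant $C$ such that $|\int\eta|\le C\max_s\ell(\rho(s))$ along every path of the family.
\end{cor}

\section{The action function on opers}\label{sec:action}

Paths of opers are not semialgebraic, and along them the integral of $\eta$ is much larger. We compute it by comparing $\eta$ with the gauge theoretic primitive of the symplectic form.

\subsection{Variation of flat connections}

For a flat connection $d+A$, with $g$ and $\rho$ as in \eqref{eq:dev}, write $\rho_j=\rho(\gamma_j)$ and set
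\[
F(A)=\int_D\nu(g)-\sum_j\int_{\sigma_j}\lambda(\rho_j,g).
\]

\begin{prop}\label{prop:var}
Let $A_s$, for $s\in I=[0,1]$, be a smooth path of flat connections with monodromy in $\CR$. Then
\[
F(A_1)-F(A_0)=\int_I\rho^*\eta+\im\int_I\Big(\int_\Sigma\tr(\dot A\wedge A)\Big)ds.
\]
\end{prop}

\begin{proof}
Regard $g$ as a map on $I\times D$. As $\rho_j$ depends only on $s$, we have $\nu(\rho_j)=0$, and so $\nu(g)-\nu(\rho_jg)=\kappa(\rho_j,g)-\im(\rho_j|g)$. Stokes' theorem and Lemma \ref{lem:nu} give
\[
-\im\int_{I\times D}\chi(g)=\Big[\int_D\nu(g)\Big]_0^1-\sum_j\int_{I\times\sigma_j}\big(\kappa(\rho_j,g)-\im(\rho_j|g)\big).
\]
At the ends of $\sigma_j$ the map $g$ equals $\rho(\delta_j^\pm)$. Hence a second use of Stokes' theorem gives
\[
\sum_j\int_{I\times\sigma_j}\kappa(\rho_j,g)=\Big[\sum_j\int_{\sigma_j}\lambda(\rho_j,g)\Big]_0^1+\int_I\rho^*\eta .
\]
It therefore remains to show that
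\begin{equation}\label{eq:cs}
\int_{I\times D}\chi(g)+\sum_j\int_{I\times\sigma_j}(\rho_j|g)=-\int_I\Big(\int_\Sigma\tr(\dot A\wedge A)\Big)ds.
\end{equation}
Put $\xi=g^{-1}\dot g$. Then $\chi(g)=ds\wedge\tr(\xi A\wedge A)$ and $(\rho_j|g)=ds\wedge\tr(\rho_j^{-1}\dot\rho_j\,gAg^{-1})$. For fixed $s$, the equations $\dot A=d\xi+[A,\xi]$ and $dA=-A\wedge A$ give
\[
\tr(\xi A\wedge A)=d\tr(\xi A)-\tr(\dot A\wedge A).
\]
Finally $\xi(\gamma_jz)=\xi(z)+g^{-1}\rho_j^{-1}\dot\rho_j\,g$, so that
\[
\int_{\partial D}\tr(\xi A)=-\sum_j\int_{\sigma_j}\tr(\rho_j^{-1}\dot\rho_j\,gAg^{-1}).
\]
This cancels the second term on the left of \eqref{eq:cs}, as required.
\end{proof}

\subsection{Growth along the opers}

With $\Theta$ as in \eqref{eq:A}, define the \emph{action function} on $\Op(X)\times\R_{>0}$ by
\[
\CF(q,t)=F(A_{q,t})-\im\int_\Sigma\tr(\Theta\wedge A^0)-c_0\log t,\qquad c_0=2\im\int_\Sigma\tr\big(\ad e_-\wedge\ad(\psi e_1)\big).
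\]

\begin{prop}\label{prop:growth}
The differential $d\CF$ is the pullback of $\eta$ by $(q,t)\mapsto\rho_{q,t}$. There are constants $c,C>0$ such that, for all $q$ and all $1\le t\le t(q)$,
\[
\CF(q,t)\ge c\,t(q)^2-C,\qquad \ell(\rho_{q,t})\le C\,t(q).
\]
\end{prop}

\begin{proof}
Along a path $(q,t)$ we have $\tr(\dot A\wedge A)=\tr(\dot\Theta\wedge A^0)+\tr(\dot\Theta\wedge\Theta)$. The wedge of two $(1,0)$-forms vanishes, and an endomorphism of $E$ of positive degree is traceless. So only the pairing of $e_-$ with $\psi e_1$ contributes to the second term, and $\im\int_\Sigma\tr(\dot\Theta\wedge\Theta)=c_0\dot t/t$. The first claim now follows from Proposition \ref{prop:var}.

For the estimates, suppose first that $t=t(q)$, and put $a_i=t^{-d_i}q_i$. Then $\|a_i\|\le1$, and uniformly on $\Sigma$,
\[
A_{q,t}=t\varphi_a+O(1),\qquad \varphi_a=\ad\Big(e_-+\sum_ia_ie_i\Big).
\]
Thus $g^{-1}dg=O(t)$. By Gr\"onwall's inequality $\ell(g)=O(t)$ on any fixed compact set, and so $\ell(\rho_{q,t})=O(t)$. By Proposition \ref{prop:lambda}(1) the integrals over the sides $\sigma_j$ are $O(t)$, and so are the last two terms of $\CF$.

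The form $\varphi_a$ has type $(1,0)$, say $\varphi_a=B_a\,dz$ locally. As $\dist(\,\cdot\,,\CN)$ is invariant under unitary conjugation, Lemma \ref{lem:nu} gives
\[
\int_D\nu(g)\ge t^2\,\Delta(a)-Ct,\qquad \Delta(a)=\int_\Sigma\dist(B_a,\CN)^2\,dx_1\wedge dx_2 .
\]
The function $\Delta$ is continuous. By Kostant's theorem \cite{Ko}, the only nilpotent element of the slice $e_-+\sum\C e_i$ is $e_-$. Hence $\Delta(a)>0$ for $a\ne0$. When $t\ge2$, the point $a$ lies in the compact set $\frac12\le\sum\|a_i\|^{2N/d_i}\le1$, on which $\Delta$ has a positive minimum. The opers with $t(q)\le2$ form a compact set. This proves both estimates for $t=t(q)$.

For $1\le t\le t(q)$, the representation $\rho_{q,t}$ is the conjugate of $\rho_{q,t(q)}$ by $(t(q)/t)^H$. So $\ell(\rho_{q,t})\le Ct(q)$. The paths $s\mapsto s^{-H}\rho\,s^H$, with $\rho$ and the interval of $s$ as parameters, form a semialgebraic family. By Corollary \ref{cor:eta} and the first claim, $|\CF(q,t)-\CF(q,t(q))|\le Ct(q)$, which completes the proof.
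\end{proof}

\begin{rem}
No assumption was made on the spectral curve of $\varphi_a$, which may be singular or non-reduced. The orientation convention does matter, since it ensures that all components of $\Sigma$ contribute to $\Delta$ with the same sign.
\end{rem}

\section{Intersections with algebraic branes}\label{sec:disc}

Let $\CL$ be an irreducible algebraic brane. By resolution of singularities there is a proper birational morphism $\mu:\tilde\CL\to\CL$, an isomorphism over the smooth locus, such that $\tilde\CL$ is the complement of a simple normal crossings divisor in a smooth projective variety $\bar\CL$. Since $\Omega$ vanishes on a dense open subset of $\CL$, the form $\mu^*\eta$ is closed.

\subsection{Periods on the brane}

\begin{prop}\label{prop:periods}
There are a closed holomorphic $1$-form $\omega$ and a smooth real function $V$ on $\tilde\CL$ such that
\[
\mu^*\eta=\re\omega+dV,\qquad |V|\le C\,\ell\circ\mu .
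\]
If $\mu^*\eta$ is exact, one may take $\omega=0$.
\end{prop}

\begin{proof}
By Deligne \cite[Section 3.2]{De}, the holomorphic $1$-forms on $\tilde\CL$ with logarithmic poles at infinity are closed, and their classes form the subspace $F^1$ of $H^1(\tilde\CL,\C)$. The only Hodge types in $H^1$ are $(1,0)$, $(0,1)$ and $(1,1)$, so $H^1=F^1+\overline{F^1}$. Thus the real class of $\mu^*\eta$ is that of $\re\omega$ for a logarithmic form $\omega$, which we take to be zero if the class is zero. This defines $V$ up to a constant.

It suffices to bound $V$ near each point of the compact variety $\bar\CL$. Choose algebraic local coordinates $z_1,\dots,z_d$ in which the divisor is $z_1\cdots z_k=0$, scaled so that they give a semialgebraic chart on a neighbourhood of the closed unit polydisc. For $z$ in the polydisc and off the divisor, put $m(z)=-\log|z_1\cdots z_k|$, and consider the path
\[
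z_j(s)=(1-s)z_j+s\,z_j/|z_j|\quad(j\le k),\qquad z_j(s)=z_j\quad(j>k).
\]
These paths form a semialgebraic family. They end in a compact subset of $\tilde\CL$, where $V$ is bounded. Since $\omega$ is logarithmic, its integral along the path is $O(1+m(z))$. The entries of $\mu$ are meromorphic with poles on the divisor, so $\ell(\mu(z(s)))=O(1+m(z))$. By Corollary \ref{cor:eta}, the integral of $\mu^*\eta$ is also $O(1+m(z))$. Hence $|V(z)|\le C(1+m(z))$.

Finally, since $\mu$ is proper, the semialgebraic function $e^{-\ell\circ\mu}$ extends continuously by zero over the divisor. The \L ojasiewicz inequality \cite[Section 2.6]{BCR} bounds a power of it by $C|z_1\cdots z_k|$. Thus $m\le C\,\ell\circ\mu$, and the result follows.
\end{proof}

\subsection{Discreteness}

\begin{thm}\label{thm:main}
For every algebraic brane $\CL$, the set $Z=\{q\in\Op(X):\rho_q\in\CL\}$ is closed and discrete.
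\end{thm}

\begin{proof}
We may assume that $\CL$ is irreducible. Consider the closed complex analytic set
\[
\tilde Z=\{(q,x)\in\Op(X)\times\tilde\CL:\ \rho_q=\mu(x)\}.
\]
Its projection to $\Op(X)$ is proper and has image $Z$. Define a continuous function on $\tilde Z$ by $\Psi(q,x)=\CF(q,1)-V(x)$. By Propositions \ref{prop:growth} and \ref{prop:periods},
\[
\Psi(q,x)\ \ge\ c\,t(q)^2-C\,t(q).
\]
Hence the sublevel sets of $\Psi$ are compact.

On the smooth locus of $\tilde Z$ the two pullbacks of $\eta$ agree, so that $d\Psi=\re\omega$. Let $W$ be a local holomorphic primitive of $\omega$. Then $\Psi-\re W$ is constant on the smooth part of each local branch of $\tilde Z$, and by continuity it is locally constant on $\tilde Z$. Thus $\Psi$ is locally the real part of a holomorphic function.

On each connected component of $\tilde Z$ the function $\Psi$ attains its minimum. By the maximum principle for complex spaces, applied to $e^{-W}$, the set where it does so is open. So $\Psi$ is constant on the component, which is therefore compact. The linear coordinates of $\Op(X)$ are then constant on it, and it projects to a single point. The components of $\tilde Z$ are locally finite and the projection is proper, so every bounded subset of $\Op(X)$ meets $Z$ in a finite set.
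\end{proof}

\begin{rem}
The theorem holds equally for a connected simple group $G'$ with adjoint quotient $G$, such as $SL(n,\C)$. Indeed, finitely many $G'$-opers lie over each $G$-oper, and the map of representation varieties is a finite covering of its image which preserves $\Omega$.
\end{rem}

\begin{rem}
For $G=PSL(2,\C)$, the squared traces of the curves of a pants decomposition form an integrable system on $\CM$, whose regular fibres are algebraic and Lagrangian. Theorem \ref{thm:main} shows that prescribing a regular value of these traces leaves a discrete set of projective structures on $X$. Conditions of this type are the ones used in \cite{NRS}.
\end{rem}

\section{Involutions and $3$-manifolds}\label{sec:top}

The brane of \cite{BS} is Lagrangian because the involution changes the sign of the fundamental class. We shall see that the same argument applies to $\eta$ as well as to $\Omega$. We call an algebraic brane \emph{exact} if $\mu^*\eta$ is exact for each of its irreducible components.

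\begin{prop}\label{prop:exact}
Let $j:\Sigma\to M$ be a continuous map to a finite CW complex, such that $j_*[\Sigma]=0$ in $H_2(M,\R)$. Let $\CL_M\subset\CR$ be the Zariski closure of the set of representations whose flat bundle is pulled back from $M$. Then $\CL_M$ is an exact algebraic brane.
\end{prop}

\begin{proof}
Discard the components of $M$ which miss $j(\Sigma)$, and join a new point by an arc to the image of each base point. Let $\Gamma$ be the fundamental group of the resulting space. Then $\Hom(\Gamma,G)$ parametrizes flat bundles on $M$ with a frame for each base point. So $\CL_M$ is the closure of its image in $\CR$, and is invariant under conjugation.

By hypothesis the image of $\mathbf{c}$ in the real bar complex of $\Gamma$ is a boundary $\partial\mathbf{b}$. By \eqref{eq:cocycle}, the form
\[
\lambda(h,l)-\lambda(gh,l)+\lambda(g,hl)-\lambda(g,h)
\]
is closed on the simply connected manifold $S^3=S\times S\times S$. Write it as $dv$. The pullback of $\eta$ to $\Hom(\Gamma,G)$ is then $\langle\lambda,\partial\mathbf{b}\rangle=d\langle v,\mathbf{b}\rangle$.

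Each irreducible component $\CL$ of $\CL_M$ is dominated by a component of $\Hom(\Gamma,G)$. A smooth Zariski open subset of the latter maps submersively to the smooth locus of $\CL$. So $\im\Omega=d\eta$ vanishes on this locus, and since its tangent spaces are complex, so does $\Omega$. A dominant morphism between smooth connected varieties has image of finite index on fundamental groups, and is therefore injective on $H^1(\,\cdot\,,\R)$. Applying this to the induced map to $\tilde\CL$ shows that $\mu^*\eta$ is exact.
\end{proof}

The hypothesis holds when $M$ is a compact oriented $3$-manifold with boundary $\Sigma$. It also holds when $M$ is the mapping torus of an orientation reversing diffeomorphism $f$, for then $j_*[\Sigma]=j_*f_*[\Sigma]=-j_*[\Sigma]$. A flat bundle extends over the mapping torus exactly when it is isomorphic to its pullback by $f$, and in this case we write $\CL_f$ for $\CL_M$. From Theorem \ref{thm:main} we obtain:

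\begin{thm}\label{thm:3man}
If $M$ is a compact oriented $3$-manifold with oriented boundary $\Sigma$, the opers on $X$ whose flat connection extends over $M$ form a closed discrete subset of $\Op(X)$. The same holds for the opers whose monodromy is fixed, up to conjugation, by an orientation reversing diffeomorphism $f$ of $\Sigma$.
\end{thm}

No compatibility between $f$ and the complex structure $X$ is required.

\section{Varying the complex structure}\label{sec:vary}

Let $\CT$ be the Teichm\"uller space of $\Sigma$. We use the following results of Sanders \cite{Sa}, applied to each component. The marked opers form a complex manifold $\CO$, with a holomorphic submersion $\CO\to\CT$ whose fibres are the spaces $\Op(X)$. The monodromy map $\CO\to\CM$ is holomorphic. The parametrization of Section \ref{sec:opers}, which takes the Fuchsian oper as origin, identifies $\CO$ smoothly with the vector bundle of differentials over $\CT$. Note also that $\dim\CM=2\dim\Op(X)$.

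Let $f$ be an orientation reversing involution of $\Sigma$. It acts on $\CM$ by a holomorphic anti-symplectic involution, so that, as in \cite[Section 3]{BS}, its fixed point set is a closed complex Lagrangian submanifold. The preimage of this submanifold in $\CR$ is the set of simple points of $\CL_f$, which is therefore smooth. We denote its preimage in $\CO$ by $\CZ_f$.

\begin{thm}\label{thm:cover}
Near each of its points, $\CZ_f$ is a finite branched covering of an open subset of $\CT$. Every real analytic path $X:[0,1]\to\CT$ has a continuous lift to $\CZ_f$ starting at any given point over $X(0)$. In particular, each connected component of $\CZ_f$ maps onto $\CT$.
\end{thm}

\begin{proof}
The set $\CZ_f$ is locally defined in $\CO$ by $\dim\Op(X)$ holomorphic equations, so its local branches have dimension at least $\dim\CT$. By Theorem \ref{thm:3man} its fibres over $\CT$ are discrete. Hence the projection is locally finite, and $\CZ_f$ has pure dimension $\dim\CT$. This gives the first claim, and shows that the projection is open.

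The pullback of $\CZ_f$ to $[0,1]$ is a closed semianalytic set with discrete fibres over the parameter $s$. So it is a locally finite graph with compact edges, which we may subdivide so that the interior of each edge is parametrized analytically by $s$ and the initial point is a vertex. By openness, each vertex with $s<1$ has an edge along which $s$ increases. We follow such edges from the initial point. It suffices to show that the resulting path stays in a compact set, since it then reaches $s=1$ after finitely many edges.

Represent $X(s)$ by a smooth family of complex structures. Choose the frames of Section \ref{sec:opers} smoothly in $s$, together with smooth bases of the spaces of differentials, which we declare to be orthonormal. Then $q$ lies in a fixed vector space, and $A$, $\rho$ and $\CF$ are smooth functions of $(s,q,t)$. By compactness of $[0,1]$, the proof of Proposition \ref{prop:growth} gives constants independent of $s$. By Propositions \ref{prop:var} and \ref{prop:growth},
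\[
d\CF=\rho^*\eta+\varepsilon\,ds,\qquad
\varepsilon=\im\int_\Sigma\tr(\partial_sA\wedge A)-\partial_s\Big(\im\int_\Sigma\tr(\Theta\wedge A^0)+c_0\log t\Big),
\]
where $\partial_s$ is taken with $q$ and $t$ fixed. At $t=t(q)$ the forms $A$ and $\partial_sA$ are $O(t)$ by \eqref{eq:A}, and so $|\varepsilon|\le Ct^2$.

Let $q(s)$ be our lift, put $t(s)=t(q(s))$, and let $\rho(s)$ be the monodromy at $(s,q(s),t(s))$. This path consists of simple points of $\CL_f$, so it stays in the smooth locus of one irreducible component. By Propositions \ref{prop:periods} and \ref{prop:exact}, on that locus $\eta=dV$ with $|V|\le C\ell$. The continuous function
\[
\Psi(s)=\CF(s,q(s),t(s))-V(\rho(s))
\]
thus satisfies $\Psi\ge c\,t^2-C$, and in the interior of each edge $|\Psi'|=|\varepsilon|\le Ct^2$. It follows that $|\Psi'|\le C_1(\Psi+C_2)$ for constants $C_1,C_2$ independent of the edge. By Gr\"onwall's inequality $\Psi$ is bounded along the lift. Hence so is $t(s)$, and the lift stays in a compact set.

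The last claim follows because any two points of $\CT$ are joined by a piecewise real analytic path.
\end{proof}

Now let $\Sigma_0$ be connected, and let $f$ exchange the two components of $\Sigma=\Sigma_0\sqcup\overline{\Sigma}_0$. Theorems \ref{thm:3man} and \ref{thm:cover} give simultaneous uniformization for opers:

\begin{cor}\label{cor:bers}
For any complex structures $X_1,X_2$ on $\Sigma_0$, the pairs of $G$-opers on $X_1$ and $\overline{X}_2$ with conjugate monodromies form a closed discrete set. Each such pair can be deformed, through pairs with conjugate monodromies, to one lying over any prescribed pair of marked complex structures.
\end{cor}

\begin{rem}
For $G=PSL(2,\C)$ the quasi-Fuchsian pairs give the family of Bers, and Corollary \ref{cor:bers} is due to Baba \cite{Ba}. The intersection studied in \cite{EFK,GW,DW}, which contains the opers with real monodromy, is the special case $X_1=X_2$.
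\end{rem}

\appendix

\section{A calculation in rank one}\label{app}

We prove here part (3) of Lemma \ref{lem:kappa}. Let $y=p\cdot o$, and write $\zeta=\zeta_i(y)$ and $R=1+|\zeta|^2$. Since $w_i$ is constant, $\kappa(w_i,p)=-\nu(w_ip)$.

In the decomposition $w_ip=p'k'$, the matrix $k'$ acts only on the coordinates $i,i+1$. So $(p'|k')$ depends only on the corresponding diagonal blocks. These are
\[
p=\begin{pmatrix}e^{u_i}&e^{u_i}\zeta\\0&e^{u_{i+1}}\end{pmatrix},\qquad
p'=\begin{pmatrix}r_1&-r_1\bar\zeta\\0&r_2\end{pmatrix},\qquad
k'=\frac1{\sqrt R}\begin{pmatrix}\bar\zeta&-1\\1&\zeta\end{pmatrix},
\]
where $r_1=e^{u_{i+1}}/\sqrt R$ and $r_2=e^{u_i}\sqrt R$. Putting $\varrho=d\log(r_2/r_1)$ and $\alpha=\im(\bar\zeta\,d\zeta)$, we find
\[
p'^{-1}dp'=\begin{pmatrix}d\log r_1&\bar\zeta\varrho-d\bar\zeta\\0&d\log r_2\end{pmatrix},\qquad
dk'\,k'^{-1}=\frac1R\begin{pmatrix}-i\alpha&d\bar\zeta\\-d\zeta&i\alpha\end{pmatrix}.
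\]
Therefore
\[
R\,(p'|k')=i\varrho\wedge\alpha-\varrho\wedge\bar\zeta\,d\zeta+d\bar\zeta\wedge d\zeta .
\]
The imaginary parts of the first two terms cancel, and so
\[
\nu(w_ip)=\frac{2\,d\re\zeta\wedge d\im\zeta}{1+|\zeta|^2}=d\big(\log(1+|\zeta|^2)\,d\arg\zeta\big)=d\beta_i .
\]

It remains to bound $\beta_i$. The $(i,i+1)$ entry of $p^{-1}dp$ is $\theta=d\zeta+\zeta(du_i-du_{i+1})$. It is invariant under $P$, and hence has constant norm on $Y$. As the functions $u_j$ are real, $d\arg\zeta=\im(\theta/\zeta)$. Thus
\[
|\beta_i|\le C\,\frac{\log(1+|\zeta|^2)}{|\zeta|},
\]
and the right hand side is bounded. \qed

\end{document}
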